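\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\rv}{{\rm v}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title[Finite diffeomorphism for collapsed manifolds]{Finite Diffeomorphism Theorem for collapsed manifolds with lower Ricci curvature and bounded average energy}
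\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed $n$-manifold with $\Ric\ge -(n-1)$, $\diam(M)\le D$ and $\fint_M|\Rm|^{n/2}\le\Lambda$ carries a metric with sectional curvature $|K|\le 1$ and diameter at most $C(n,D,\Lambda)$. No lower volume bound is assumed, and $\Lambda$ is arbitrary. In particular, those manifolds in this class which are simply connected with finite $\pi_2$ have finitely many diffeomorphism types. This carries the theorems of Anderson--Cheeger and Jiang--Wei over to collapsed manifolds, and the theorems of Petrunin--Tuschmann and Fang--Rong down to the critical integral curvature bound. The main step is to show that collapsing excludes bubbling.
\end{abstract}

\maketitle

\section{Introduction}

Cheeger's finiteness theorem \cite{Ch70} says that the closed manifolds $M^n$ with
\[
|K_M|\le 1,\qquad \Vol(M)\ge \rv>0,\qquad \diam(M)\le D
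\]
fall into finitely many diffeomorphism types. It has been extended in two directions, by rather different methods.

The first direction weakens the curvature bound. A lower Ricci bound alone is not enough, by Perelman's examples \cite{Pe97}. Anderson--Cheeger \cite{AnCh} obtained finiteness from $|\Ric|\le n-1$ and a bound on the scale invariant energy $\int_M|\Rm|^{n/2}$, and in dimension four Cheeger--Naber \cite{CN15} showed that this energy bound is automatic. Jiang--Wei \cite{JW} removed the upper Ricci bound: the class
\begin{align}\label{e:JW}
\Ric\ge -(n-1),\quad \Vol(M)\ge \rv>0,\quad \diam(M)\le D,\quad \int_M|\Rm|^{n/2}\le\Lambda
\end{align}
has finitely many diffeomorphism types. See \cite{HP} for small energy under a Sobolev inequality and \cite{DL} for K\"ahler manifolds. All these results concern noncollapsed manifolds.

The second direction gives up the volume bound. Using the theory of Cheeger--Fukaya--Gromov \cite{CFG}, Petrunin--Tuschmann \cite{PT} and Fang--Rong \cite{FR} proved finiteness for simply connected manifolds with finite $\pi_2$, $|K_M|\le1$ and $\diam(M)\le D$. Here the curvature bound is pointwise and two sided.

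In this paper we do both at once. When the volume may be small, integral curvature has to be averaged. For $n\ge3$ let us denote
\[
\cM(n,D,\Lambda):=\Big\{(M^n,g)\text{ closed}:\ \Ric\ge-(n-1),\ \diam(M)\le D,\ \fint_M|\Rm|^{n/2}\le\Lambda\Big\}.
\]
The class \eqref{e:JW} is contained in $\cM(n,D,\Lambda/\rv)$. We have

\begin{theorem}\label{t:main}
There is $C=C(n,D,\Lambda)$ such that every $(M,g)\in\cM(n,D,\Lambda)$ carries a metric $h$ with
\[
|K_h|\le1,\qquad \diam(M,h)\le C,\qquad C^{-1}\Vol(M,g)\le \Vol(M,h)\le C\,\Vol(M,g).
\]
\end{theorem}

Conversely, a metric with $|K|\le 1$ and diameter at most $D$ lies in $\cM(n,D,C(n))$. Thus, up to the values of the constants, the two sets of conditions describe the same smooth manifolds. This gives the following finiteness theorem.

\begin{theorem}\label{t:finite}
Fix $n\ge 3$ and $D,\Lambda>0$.
\begin{itemize}
\item[(1)] The simply connected manifolds with finite $\pi_2$ in $\cM(n,D,\Lambda)$ have at most $C(n,D,\Lambda)$ many diffeomorphism types.
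\item[(2)] There are finitely many closed manifolds $E_j$ such that every simply connected manifold in $\cM(n,D,\Lambda)$ is diffeomorphic to the quotient of some $E_j$ by a free torus action.
\item[(3)] The Betti numbers of the manifolds in $\cM(n,D,\Lambda)$, over any field, are at most $C(n,D,\Lambda)$.
\end{itemize}
\end{theorem}

For an averaged $L^q$ bound with $q>n/2$ the energy cannot concentrate, and one can smooth by Ricci flow, see Dai--Petersen--Wei \cite{DPW}. At the critical exponent, Chen--Wei--Ye \cite{CWY} treated the case of small $\Lambda$ and showed that $M$ is then an infranilmanifold. For large $\Lambda$ the energy can concentrate, which is why \cite{AnCh} and \cite{JW} need a decomposition into bodies and necks. One might therefore expect Theorem \ref{t:main} to require a theory of collapsed bubbles. Our main new result is that there are no such bubbles. To state it, put
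\[
\cE_r(x):=r^n\fint_{B_r(x)}|\Rm|^{n/2},
\]
which is scale invariant.

\begin{theorem}[Collapsing excludes bubbling]\label{t:nobubble}
Given $n\ge3$ and $\Lambda,\epsilon>0$, there exist $\rv_0,r_0>0$ with the following property. Suppose that $B_2(p)\subset (M^n,g)$ has compact closure, that $\Ric\ge-(n-1)$ on it, and that
\[
\fint_{B_2(p)}|\Rm|^{n/2}\le\Lambda,\qquad \Vol(B_2(p))\le \rv_0 .
\]
Then $\cE_r(x)\le\epsilon$ for all $x\in B_1(p)$ and $r\le r_0$.
\end{theorem}

So small volume can take the place of small energy in $\epsilon$-regularity. We record two consequences.

\begin{theorem}\label{t:flow}
Given $n\ge 3$, $D,\Lambda>0$ and $\alpha\in(0,1)$, there exist $\rv_0,T,C>0$ such that the following holds. If $(M,g)\in\cM(n,D,\Lambda)$ and $\Vol(M)\le\rv_0$, then the Ricci flow from $g$ exists on $[0,T]$, and
\[
|\Rm_{g(t)}|\le\frac{\alpha}{t},\qquad C^{-1}d_g^{\,1+\alpha}\le d_{g(T)}\le Cd_g^{\,1-\alpha},\qquad C^{-1}\le\frac{\Vol(M,g(T))}{\Vol(M,g)}\le C .
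\]
\end{theorem}

In particular, every collapsed Gromov--Hausdorff limit of $\cM(n,D,\Lambda)$ is bi-H\"older homeomorphic to a limit of manifolds with bounded curvature. By Fukaya \cite{Fu}, the latter is the quotient of a manifold by an action of $O(n)$.

\begin{corollary}\label{c:Einstein}
Suppose that $B_2(p)$ has compact closure in an Einstein $n$-manifold with $|\Ric|\le n-1$. If $\fint_{B_2(p)}|\Rm|^{n/2}\le\Lambda$ and $\Vol(B_2(p))\le\rv_0(n,\Lambda)$, then $|\Rm|\le C(n,\Lambda)$ on $B_1(p)$.
\end{corollary}

For $n=4$ the corollary is contained in the stronger $\epsilon$-regularity theorem of Cheeger--Tian \cite{CT}. Their passage from bounded to small average energy is the closest precedent for Theorem \ref{t:nobubble}. It uses the fact that the Chern--Gauss--Bonnet integrand of an Einstein four-manifold is a multiple of $|\Rm|^2$, which has no analogue here.

\begin{remark}
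The topological conditions in Theorem \ref{t:finite}(1) cannot be dropped, as lens spaces and Aloff--Wallach spaces show. For $n\ge5$ the average cannot be replaced by the integral: products of Perelman's four-manifolds \cite{Pe97} with very small flat tori would contradict Theorem \ref{t:finite}(3). Finally, consider a hyperk\"ahler ALE space asymptotic to $\mathbb R^4/\mathbb Z_k$, scaled down very far. The ball $B_2(p)$ has volume of order $1/k$, the energy concentrates at $p$, and $\fint_{B_2(p)}|\Rm|^q$ is as small as we like for any given $q<2$. So in Theorem \ref{t:nobubble} the exponent cannot in general be lowered, and $\rv_0$ must depend on $\Lambda$.
\end{remark}

Let us describe the proof. When $\Vol(M)\ge\rv_0$, Theorem \ref{t:main} follows from the theorem of Jiang--Wei, which we use and do not reprove. Our work is in the collapsed case. If Theorem \ref{t:nobubble} fails, we look at the smallest scale of concentration. There we find a collapsed body region surrounded by a long neck with little energy. We smooth the body and the neck simultaneously, each at its own scale, by running the Ricci flow from a conformal metric. We then show that the cross section of the neck is connected, has positive curvature operator, and carries the fundamental group of the body. By \cite{CFG}, a finite cover of the body has a circle action without fixed points. But a compact oriented manifold whose boundary is a real homology sphere has no such action, by a transgression argument going back to Bott \cite{Bott}. Since we argue by contradiction, the constants are not effective.

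The smoothing uses the idea of Ye \cite{Ye} and Zhang \cite{Zh} that Perelman's entropy \cite{Pe02} propagates Sobolev inequalities. This was applied at the critical exponent in \cite{CCL,CHL,CWY}. We need a version in which the volume of unit balls varies without bound from place to place, and we prove it in Section \ref{s:smoothing}.

The theorem of \cite{CWY} for small energy needs only the Sobolev constant $C_S$. We do not know whether the same is true for large energy.

\begin{question}
Does a bound on $\|\Rm\|_{L^{n/2}}C_S^2$ alone imply that a closed manifold carries a metric with a uniform bound on $|K|\,\diam^2$?
\end{question}

\section{Preliminary}

Throughout, $n\ge3$, $2^*=2n/(n-2)$, and Riemannian manifolds are connected. In this section $C$ denotes constants depending only on $n$.

\subsection{Almost volume cone and Hessian estimate}

Suppose that $B_{10r}(x)$ has compact closure and $\Ric\ge-(n-1)r^{-2}$ on it. By Bishop--Gromov comparison, for $s'\le s\le 10r$,
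\begin{align}\label{e:BG}
\Vol(B_s(x))\le C(s/s')^n\Vol(B_{s'}(x)),\qquad\text{hence}\qquad \cE_{s'}(x)\le C\cE_s(x).
\end{align}
We also have the Sobolev and Poincar\'e inequalities (see \cite{SC,CC96})
\begin{align}
\Big(\fint_{B_r(x)}|u|^{2^*}\Big)^{2/2^*}&\le C\fint_{B_r(x)}\big(r^2|\nabla u|^2+u^2\big),\qquad u\in C_c^\infty(B_r(x)),\label{e:Sob}\\
\inf_{c\in\mathbb R}\fint_{B_r(x)}|u-c|^2&\le Cr^2\fint_{B_{2r}(x)}|\nabla u|^2,\qquad u\text{ Lipschitz}.\label{e:Poin}
\end{align}
These need no lower volume bound. Neither does the following estimate of Cheeger--Colding, which underlies their almost metric cone theorem.

\begin{lemma}[{\cite[Section 4]{CC96}, \cite[Section 9]{Ch01}}]\label{l:CC}
For every $\eta>0$ there is $\delta=\delta(n,\eta)>0$ with the following property. Suppose that $B_{200r}(p)$ has compact closure, $\Ric\ge-\delta r^{-2}$ on it, and $\Vol(B_{100r}(p))\ge(1-\delta)100^n\Vol(B_r(p))$. Put $d=d(p,\cdot)$. Then there is a smooth function $f$ on $B_{4r}(p)$ with
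\[
\Delta f=n,\qquad |\nabla f|\le Cr,\qquad |f-d^2/2|\le\eta r^2,\qquad \fint_{B_{4r}(p)}|\nabla^2f-g|^2\le\eta .
\]
\end{lemma}

\begin{proof}
We recall the argument. Take $r=1$, and write $\Psi$ for quantities tending to $0$ with $\delta$. There is $s\in[20,21]$ with $s\,{\rm Area}(\partial B_s)\ge(n-\Psi)\Vol(B_s)$. By Laplacian comparison, the measure $n-\Delta(d^2/2)$ then has total variation at most $\Psi\Vol(B_s)$ on $B_s$. Solve $\Delta f=n$ with $f-d^2/2\in W^{1,2}_0(B_s)$. A barrier built from the distance to a point of $\partial B_{50}$ gives $|f|\le C$, and the Cheng--Yau estimate gives $|\nabla f|\le C$ on $B_{10}$.

Testing with $f-d^2/2$ yields $\fint_{B_s}|\nabla(f-d^2/2)|^2\le\Psi$. By the Dirichlet Poincar\'e inequality and the gradient bound, $|f-d^2/2|\le\Psi$ on $B_9$, and so $\fint_{B_9}\big||\nabla f|^2-2f\big|\le\Psi$. Finally, integrate the Bochner inequality
\[
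\tfrac12\Delta(|\nabla f|^2-2f)\ge|\nabla^2f-g|^2-\delta|\nabla f|^2
\]
against a cutoff function with bounded Laplacian \cite{CC96}.
\end{proof}

Where the energy is small, the Hessian is more integrable. An iteration of this kind is used in \cite{CHL}.

\begin{lemma}\label{l:Hess}
There is $\epsilon(n)>0$ with the following property. Suppose that $B_{10}(x)$ has compact closure, $\Ric\ge-(n-1)$ on it, and $\cE_1(x)\le\epsilon(n)$. If $\Delta f$ is constant on $B_1(x)$, $|\nabla f|\le1$ and $\fint_{B_1(x)}|\nabla^2f|^2\le1$, then $\fint_{B_{1/2}(x)}|\nabla^2f|^{2n/3}\le C$.
\end{lemma}

\begin{proof}
For $n=3$ this follows from \eqref{e:BG}. Let $n\ge4$ and $H=\nabla^2f$. Integrals and norms refer to the normalized measure on $B_1(x)$. Commuting derivatives gives $\Delta H={\rm div}(\Rm*\nabla f)+\Rm*H$. Let $2\le q\le n-2$, let $0\le\chi\le1$ be a cutoff function, and put $w=\chi|H|^{q/2}$. Test the equation with $\chi^2|H|^{q-2}H$, and use Young's inequality and \eqref{e:Sob}. We get
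\[
\|w\|_{2^*}^2\le C\int\Big(\chi^2|\Rm|^2|H|^{q-2}+|\Rm|w^2+(\chi^2+|\nabla\chi|^2)|H|^q\Big).
\]
We have $\chi^2|H|^{q-2}\le w^{2(q-2)/q}$. Moreover, $q\le n-2$ is equivalent to $\frac4n+\frac{(q-2)(n-2)}{qn}\le1$. So by H\"older's inequality the first two terms are at most
\[
C\|\Rm\|_{n/2}^2\big(1+\|w\|_{2^*}^2\big)+C\|\Rm\|_{n/2}\|w\|_{2^*}^2 .
\]
For $\epsilon(n)$ small the multiples of $\|w\|_{2^*}^2$ can be absorbed. Thus an $L^q$ bound for $H$ gives an $L^{qn/(n-2)}$ bound on a smaller ball. Starting from $q=2$, we reach $q=n-2$ in finitely many steps, and then obtain an $L^n$ bound on $B_{1/2}(x)$.
\end{proof}

\subsection{Collapsing with bounded curvature}

We use the following form of the theorem of Fukaya and Cheeger--Fukaya--Gromov. See \cite[Section 5]{Ro} and \cite[Section 2.1]{HRW} for expositions.

\begin{theorem}[\cite{Fu,CFG}]\label{t:CFG}
Given $n$ and $b,\eta>0$, there is $\rv>0$ with the following property. Let $(Z^n,h)$ be closed with $|K|\le b$, $\diam(Z)\le b$ and $\Vol(Z)\le\rv$. Then $Z$ has a pure nilpotent Killing structure whose orbits are compact, have positive dimension and have diameter at most $\eta$. This structure has an invariant metric $h'$ with $|h'-h|+|\nabla^{h'}-\nabla^h|\le\eta$.
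\end{theorem}

\begin{remark}\label{r:torus}
A pure structure is a locally constant sheaf of nilpotent Lie algebras of local Killing fields. If $\pi_1(Z)$ is finite, it lifts to a nilpotent algebra of global Killing fields on the compact universal cover $\tilde Z$. The isometry group is compact, so this algebra is abelian, and the closure of the group it generates is a torus. This torus acts on $\tilde Z$ by isometries of $h'$ without fixed points, and each orbit projects to a subset of $Z$ of diameter at most $\eta$.
\end{remark}

\section{Smoothing with small $L^{n/2}$ of Riemannian curvature}\label{s:smoothing}

We will run the Ricci flow from a conformal metric which has no lower Ricci bound. So in this section we assume only the following.

\begin{definition}
A closed manifold $(M^n,g)$ is \emph{$S$-regular} if, for every $x\in M$, we have $\Vol(B_{2r}(x))\le S\Vol(B_r(x))$ for $r\le2$, and
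\[
\Big(\fint_{B_2(x)}|u|^{2^*}\Big)^{2/2^*}\le S\fint_{B_2(x)}\big(|\nabla u|^2+u^2\big)\qquad\text{for all }u\in C_c^\infty(B_2(x)).
\]
\end{definition}

Put $v(x)=\Vol(B_1(x))$, and for a function $w\ge0$ put
\[
w^*(x)=\sup_{z\in M}\,e^{-d(x,z)}\fint_{B_1(z)}w .
\]
Balls and distances without a superscript or subscript refer to the initial metric $g$.

\begin{proposition}\label{p:smooth}
There exist $\epsilon_1,C,C_k>0$, depending only on $n$, $S$ (and $k$), with the following property. Let $(M^n,g)$ be $S$-regular with $\epsilon:=\sup_M\cE_1\le\epsilon_1$. Then the Ricci flow $g(t)$ from $g$ exists on $[0,1]$ and $t|\Rm|\le C\epsilon^{2/(3n)}$. The metric $h=g(1)$ satisfies:
\begin{itemize}
\item[(1)] $|\nabla^k\Rm_h|\le C_k$ for $k\ge0$, and $|\Rm_h|^{3n/2}\le C\,(|\Rm_g|^{n/2})^*$.
\item[(2)] $\Vol_h(B^h_1(x))\ge C^{-1}v(x)$ and $\Vol_h(B_1(x))\le Cv(x)$.
\item[(3)] $d_g-C\le d_h\le C(d_g+1)$.
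\item[(4)] Let $F_0$ be smooth with $|\nabla F_0|_g\le L$, where $L\ge1$. Then there is a smooth $F$ with $|F-F_0|\le CL$, $|\nabla_h^kF|_h\le C_kL$ for $k\ge1$, and
\[
\min\big\{1,|\nabla_h^2F-h-2\Ric_h|_h\big\}^{n+2}\le CL^n\,\big(|\nabla_g^2F_0-g|^2\big)^* .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $Q_t(u)=\int(|\nabla u|^2+u^2)\,dV_t$, computed in $g(t)$. Let $\delta_0=\delta_0(n)$ be small. In Steps 1--4 we work on an interval $[0,T]$, $T\le1$, on which
\begin{align}\label{e:apriori}
t|\Rm|\le1\qquad\text{and}\qquad \int|\Rm|u^2\,dV_t\le\delta_0\,Q_t(u)\quad\text{for all }u.
\end{align}
The conclusions of Steps 2 and 3 at $t=0$ do not use \eqref{e:apriori}.

\medskip\noindent\textbf{Step 1: weights.}
Let $P_tu$ solve $\partial_tu=\Delta_{g(t)}u$ with initial value $u$. Along the flow,
\[
(\partial_t-\Delta)|\nabla u|^2=-2|\nabla^2u|^2,\qquad (\partial_t-\Delta)|\nabla^2u|^2\le c(n)|\Rm||\nabla^2u|^2 .
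\]
Hence $|\nabla u|^2$ and $t|\nabla^2u|^2+C|\nabla u|^2$ are subsolutions. If $u$ is $L$-Lipschitz, it follows that $|\nabla^2P_tu|\le CLt^{-1/2}$. Integrating in time, we get
\begin{align}\label{e:heat}
|\nabla P_tu|\le L,\qquad |P_tu-u|\le CL .
\end{align}

By doubling, $|\log v(x)-\log v(y)|\le(1+d(x,y))\log S$. So the function
\[
\varphi_0(x)=\inf_y\big(\log v(y)+d(x,y)\log S\big)
\]
is $C$-Lipschitz and $|\varphi_0-\log v|\le C$. Let $\cN$ be a maximal $1$-separated subset of $M$. By doubling, a ball of radius $R$ contains at most $Ce^{CR}$ points of $\cN$. Fix $A=A(n,S)\ge2$ such that $\sum_{z\in\cN}e^{-Ad(x,z)/n}\le C$ for all $x$. Define
\[
\varphi=P_t\varphi_0,\qquad \psi_x=P_t\big(d(x,\cdot)\big),\qquad \omega_x=e^{-\varphi-A\psi_x}.
\]
By \eqref{e:heat},
\begin{align}\label{e:weights}
|\varphi-\log v|+|\psi_x-d(x,\cdot)|\le C,\qquad |\nabla\omega_x|\le C\omega_x,\qquad \partial_t\omega_x\le\Delta\omega_x .
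\end{align}
In particular $\omega_x\ge C^{-1}v(x)^{-1}$ on $B_1^{g(t)}(x)$. Summing over the unit balls centered on $\cN$ gives
\begin{align}\label{e:initial}
\int w\,\omega_x\,dV_0\le Cw^*(x).
\end{align}

\medskip\noindent\textbf{Step 2: the Sobolev inequality.}
We claim that at each time $t\in[0,T]$,
\begin{align}\label{e:WS}
\|e^{\varphi/n}u\|_{2^*}^2\le C\,Q_t(u).
\end{align}
Suppose $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C$. By the triangle inequality in $L^{2^*/2}$, it suffices to prove \eqref{e:WS} for each $\chi_ju$. At $t=0$ take a partition subordinate to the balls $B_2(z)$, $z\in\cN$. Then \eqref{e:WS} follows from $S$-regularity.

Let $\|u\|_2=1$ and $0<\tau\le2$. At $t=0$, Jensen's inequality and \eqref{e:WS} give
\[
\int u^2\log(u^2e^{\varphi})\le\frac n2\log\|e^{\varphi/n}u\|_{2^*}^2\le\tau\int|\nabla u|^2-\frac n2\log\tau+C .
\]
We take $\delta_0$ so small that \eqref{e:apriori} implies $\int|R|u^2\le Q_t(u)$ for the scalar curvature $R$. Then Perelman's functional
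\[
\mathcal W(g,u,\tau)=\int\big(\tau(4|\nabla u|^2+Ru^2)-u^2\log u^2\big)-\frac n2\log(4\pi\tau)-n
\]
satisfies $\mathcal W(g(0),u,\tau)\ge\int u^2\varphi_0-C$.

Now let $u>0$ with $\|u\|_2=1$ be given at time $t$, and let $\tau\le1$. Evolve $u^2$ backwards by the conjugate heat equation to $u_0^2$ at time $0$. The integral $\int u^2\varphi$ is conserved, because $\varphi$ solves the heat equation. By Perelman's monotonicity \cite{Pe02},
\[
\mathcal W(g(t),u,\tau)\ge\mathcal W(g(0),u_0,\tau+t)\ge\int u^2\varphi\,dV_t-C .
\]
Choosing $\tau=1/Q_t(u)$, we obtain
\[
\int u^2\log(u^2e^{\varphi})\,dV_t\le\frac n2\log\big(CQ_t(u)\big).
\]
By approximation this holds for all Lipschitz $u$ with $\|u\|_2=1$. Also $\int u^2\log u^2\ge-2\log\|u\|_1$ by Jensen's inequality. So functions supported in a slab $\{|\varphi-j|\le1\}$, $j\in\mathbb Z$, satisfy the Nash inequality
\[
\|u\|_2^{2+4/n}\le Ce^{-2j/n}Q_t(u)\|u\|_1^{4/n}.
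\]
By the truncation argument of \cite{BCLS}, they satisfy $\|u\|_{2^*}^2\le Ce^{-2j/n}Q_t(u)$. A partition of the form $\chi_j=\chi(\varphi-j)$ now gives \eqref{e:WS}.

Put $\theta(r)=\Vol_{g(t)}(B_r^{g(t)}(x))/(v(x)r^n)$ for $r\le1$. Applying \eqref{e:WS} to $(r-d_{g(t)}(x,\cdot))_+$ gives $\theta(r)\ge C^{-1}\theta(r/2)^{(n-2)/n}$. Since $\theta$ has a positive limit at $0$, iteration yields
\begin{align}\label{e:lowervol}
\Vol_{g(t)}(B_r^{g(t)}(x))\ge C^{-1}v(x)r^n,\qquad r\le1 .
\end{align}
Consequently, if $w\ge0$ is $L$-Lipschitz for $g(t)$ and $0\le a\le\min\{w(x),L\}$, then for $q\in\{2,n/2\}$,
\begin{align}\label{e:pointwise}
a^q(a/L)^n\le C\int w^q\omega_x\,dV_t .
\end{align}

\medskip\noindent\textbf{Step 3: curvature as a potential.}
Put $E_x(t)=\int|\Rm|^{n/2}\omega_x\,dV_t$ and $\zeta_x=e^{-A\psi_x/n}$. By H\"older's inequality and \eqref{e:WS},
\[
\int|\Rm|u^2\zeta_x^4\le E_x(t)^{2/n}\|e^{\varphi/n}\zeta_xu\|_{2^*}^2\le CE_x(t)^{2/n}\int\zeta_x^2\big(|\nabla u|^2+u^2\big).
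\]
By \eqref{e:weights}, $\sum_{x\in\cN}\zeta_x^4\ge C^{-1}$ and $\sum_{x\in\cN}\zeta_x^2\le C$. Summing over $\cN$, we get
\begin{align}\label{e:form}
\int|\Rm|u^2\,dV_t\le C\sup_xE_x(t)^{2/n}\,Q_t(u).
\end{align}

\medskip\noindent\textbf{Step 4: weighted integrals.}
Let $w>0$ satisfy $(\partial_t-\Delta)w\le c(n)|\Rm|w$, let $q\in\{2,n/2\}$, and put $U=w^{q/2}$. Since $4(q-1)/q\ge4/3$, integration by parts and \eqref{e:weights} give
\[
\frac d{dt}\int U^2\omega_x\le-\frac43\int|\nabla U|^2\omega_x+C\int U|\nabla U|\omega_x+c'(n)\int|\Rm|U^2\omega_x .
\]
Apply \eqref{e:apriori} to $U\omega_x^{1/2}$. If $2c'(n)\delta_0\le1$, the right side is at most $C\int U^2\omega_x$. Now let $\mathcal T$ be a tensor with $(\partial_t-\Delta)\mathcal T=\Rm*\mathcal T$. Take $w=(|\mathcal T|^2+\beta)^{1/2}$, let $\beta\to0$, and use \eqref{e:initial}. We obtain
\begin{align}\label{e:propagate}
\int|\mathcal T|^q\omega_x\,dV_t\le C\big(|\mathcal T(0)|^q\big)^*(x).
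\end{align}
Taking $w=1$ gives $\int\omega_x\,dV_t\le C$.

\medskip\noindent\textbf{Step 5: conclusion.}
By \eqref{e:propagate}, $E_x(t)\le C(|\Rm_g|^{n/2})^*(x)\le C\epsilon$. By Shi's estimates, $|\nabla^k\Rm|\le C_kt^{-1-k/2}$. So \eqref{e:pointwise} with $w=|\Rm|$ gives
\[
\big(t|\Rm|(x,t)\big)^{3n/2}\le C(|\Rm_g|^{n/2})^*(x)\le C\epsilon .
\]
Together with \eqref{e:form}, this shows that for small $\epsilon_1$ both inequalities in \eqref{e:apriori} hold with an extra factor $1/2$ on the right. This is true at $t=0$, and on every interval on which \eqref{e:apriori} holds. By continuity, the flow exists and satisfies \eqref{e:apriori} on $[0,1]$. This proves (1). Statement (2) follows from \eqref{e:lowervol}, \eqref{e:weights} and $\int\omega_x\,dV_1\le C$.

The lower bound in (3) holds because $\psi_x(\cdot,1)$ is $1$-Lipschitz for $h$ and differs from $d(x,\cdot)$ by at most $C$. For the upper bound it suffices to treat $d(x,y)\le1$. If $d_h(x,y)\ge2N$, then a minimal $g$-geodesic from $x$ to $y$ contains the centers of $N$ disjoint unit $h$-balls. Each contributes at least $C^{-1}$ to $\int\omega_x\,dV_1$. Hence $N\le C$.

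For (4) take $F=P_1F_0$. The bounds on $F$ follow from \eqref{e:heat} and the usual Bernstein estimates on $[1/2,1]$. Both $\nabla^2P_tF_0$ and $\Ric$ solve the Lichnerowicz heat equation $(\partial_t-\Delta_L)\mathcal T=0$, while $(\partial_t-\Delta_L)g=-2\Ric$. Hence
\[
\mathcal T=\nabla^2P_tF_0-g(t)-2t\,\Ric
\]
solves it too. At $t=1$ we have $|\nabla\mathcal T|\le CL$. Now apply \eqref{e:pointwise} and \eqref{e:propagate} with $q=2$.
\end{proof}

\section{Regularity with bounded $L^{n/2}$ of Riemannian curvature}

In this section we prove Theorem \ref{t:nobubble}. A rescaling argument, given in Section \ref{ss:proof}, reduces it to the following statement.

\begin{proposition}\label{p:nobubble}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. There do not exist closed pointed manifolds $(M_i^n,g_i,p_i)$ and positive numbers $R_i\to\infty$, $V_i\to0$ and $\Theta$ such that
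\begin{itemize}
\item[(a1)] $\Ric\ge-R_i^{-2}$ and $\cE_1\le\epsilon_0$ on $B_{R_i}(p_i)$;
\item[(a2)] $\Vol(B_1(p_i))\le\Theta V_i$, and $\Vol(B_R(p_i))\ge\Theta^{-1}V_iR^n$ for $1\le R\le R_i$;
\item[(a3)] $\int_{B_{R_i}(p_i)}|\Rm|^{n/2}\le\Theta V_i$.
\end{itemize}
\end{proposition}

Until the end of Section \ref{ss:body} we assume that such a sequence is given. We usually drop the index $i$, and write $d=d(p,\cdot)$.

\subsection{Conformal change along the neck}

\begin{lemma}\label{l:neck}
After passing to a subsequence, the following holds. For every $\delta>0$ there is $R(\delta)$ such that, for every $R'>R(\delta)$ and all large $i$,
\begin{align}
\Vol(B_r(p))&\ge(1-\delta)(r/r')^n\Vol(B_{r'}(p)) &&\text{for }R(\delta)\le r'\le r\le R',\label{e:pinch}\\
\cE_{d(x)/2}(x)&\le\delta &&\text{for }R(\delta)\le d(x)\le R'.\label{e:neckenergy}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $V_i^{-1}R^{-n}\Vol(B_R(p_i))$ and $V_i^{-1}\int_{B_R(p_i)}|\Rm|^{n/2}$ converge for every integer $R\ge1$. The first limit is nonincreasing in $R$ and at least $\Theta^{-1}$. The second is nondecreasing and at most $\Theta$. So both converge as $R\to\infty$. The convergence of the first, with volume comparison, gives \eqref{e:pinch}. The convergence of the second gives \eqref{e:neckenergy}, since $\Vol(B_{d(x)/2}(x))\ge c(n)\Theta^{-1}V_i\,d(x)^n$.
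\end{proof}

We choose parameters in the following order.
\begin{itemize}
\item A constant $K=K(n)\ge1000$ is fixed in the proof of Proposition \ref{p:neck}. Let $a$ be the integer with $128K\le2^a<256K$. Constants $C$ depend only on $n$ and $K$.
\item The constant $\epsilon_0(n)$ is fixed after Lemma \ref{l:conformal}. Let $\delta_1\le\min\{\epsilon_0,1/2\}$ be a dimensional constant, small enough for Lemma \ref{l:CC} with $\eta=1/100$ and for the application of Lemma \ref{l:Hess} below. Fix $j_0\ge1$ with $2^{j_0}\ge R(\delta_1)$.
\item Then $\sigma\le 2^{-j_0-3}$ is taken small, then $J>j_0$ large, and then $i$ large. Put $m=J+a$.
\item Finally, $s\in(0,1]$ is taken so small, depending on $i$, that $s^2|\Rm|\le\epsilon_0^{2/n}$ and $\Ric\ge-s^{-2}$ on all of $M$.
\end{itemize}

For $j_0\le j\le m$, let $f_j$ be the function of Lemma \ref{l:CC} with $r=2^j$ and $\eta=1/100$. By Lemma \ref{l:neck}, for $f_m$ we can and do use a value of $\eta\le 1/100$ which tends to $0$ as $J\to\infty$. Put $A_j=\{2^j\le d\le2^{j+1}\}$. By \eqref{e:neckenergy} and Lemma \ref{l:Hess}, suitably rescaled,
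\begin{align}\label{e:Hessfj}
\fint_{B_{2^{j-2}}(y)}|\nabla^2f_j|^{2n/3}\le C\qquad\text{for }y\in A_j .
\end{align}
Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,0.6]$ and $\chi=1$ on $[1.9,\infty)$. Then $\chi_j=\chi(4^{-j}f_j)$ extends to a smooth function on $M$ which is $0$ on $B_{2^j}(p)$ and $1$ outside $B_{2^{j+1}}(p)$. Define
\[
\rho=s+2^{\,j_0+\chi_{j_0}+\dots+\chi_{J-1}}\,(1-\chi_m)^2,\qquad \hat g=(\sigma\rho)^{-2}g .
\]
Thus $\rho$ is constant on $B_{2^{j_0}}(p)$ and comparable to $d$ on $\{2^{j_0}\le d\le2^J\}$. It equals $2^J+s$ on $\{2^J\le d\le2^m\}$. It equals $s$ outside $B_{2^{m+1}}(p)$, which magnifies the part of $M$ that we do not control until it is almost flat.

\begin{lemma}\label{l:conformal}
For $\sigma$ small, $(M,\hat g)$ is $S(n)$-regular and satisfies $\cE_1^{\hat g}\le C(\epsilon_0+\sigma^{n/4})$ everywhere.
\end{lemma}

\begin{proof}
We have $|\nabla\chi_j|\le C2^{-j}$ and $|\nabla^2\chi_j|\le C4^{-j}(1+|\nabla^2f_j|)$. The gradient of $\rho$ is supported in the sets $A_j$ with $j_0\le j<J$ or $j=m$. On each of them,
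\begin{align}\label{e:rho}
|\nabla\rho|\le C,\qquad \rho|\nabla^2\rho|\le C\big(1+(2^{-j}\rho)^{3/2}|\nabla^2f_j|\big).
\end{align}
For $j<J$ this holds because $\rho$ is comparable to $2^j$. For $j=m$ it holds because $1-\chi_m\le C(2^{-m}\rho)^{1/2}$.

Fix $x$ and put $r=\sigma\rho(x)$. For small $\sigma$, the function $\rho$ is within ten percent of $\rho(x)$ on $B_{100r}(x)$, and $\Ric\ge-r^{-2}$ there. So on this ball $\hat g$ is uniformly equivalent to $r^{-2}g$, and $B_{tr/2}(x)\subset B^{\hat g}_t(x)\subset B_{2tr}(x)$ for $t\le4$. Now $S(n)$-regularity follows from \eqref{e:BG} and \eqref{e:Sob}.

The curvature of a conformal metric satisfies
\[
|\Rm_{\hat g}|_{\hat g}\le\sigma^2\rho^2|\Rm|+C\sigma^2\big(\rho|\nabla^2\rho|+|\nabla\rho|^2\big).
\]
The first term contributes at most $C\cE_{2r}(x)$ to $\cE_1^{\hat g}(x)$, and $\cE_{2r}(x)\le C\epsilon_0$. Indeed, for $d(x)\le2^{j_0+1}$ this follows from (a1) and \eqref{e:BG}. For $2^{j_0+1}\le d(x)\le2^{m+2}$ it follows from \eqref{e:neckenergy} and \eqref{e:BG}. For the remaining $x$ it follows from the choice of $s$.

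The ball $B_{2r}(x)$ meets at most two of the sets $A_j$ above. If it meets $A_j$ at $y$, then it lies in $B_{2^{j-2}}(y)$. By H\"older's inequality, \eqref{e:Hessfj} and volume comparison,
\[
\fint_{B_{2r}(x)}|\nabla^2f_j|^{n/2}\le C(2^j/r)^{3n/4}.
\]
So by \eqref{e:rho} the second term contributes at most
\[
C\sigma^n\Big(1+(2^{-j}\rho(x))^{3n/4}(2^j/r)^{3n/4}\Big)\le C\sigma^{n/4}.\qedhere
\]
\end{proof}

Fix $\epsilon_0(n)$, and take $\sigma$ small, so that Proposition \ref{p:smooth} applies to $\hat g$. From now on $h$ is the metric which it produces.

\subsection{Topology of Neck Region}

Put
\[
\lambda=\sigma(2^J+s),\qquad \bar g=\lambda^{-2}g,\qquad \bar d=d/\lambda,\qquad \ell=8/\sigma .
\]
Then $\hat g=\bar g$ on $\{\ell/8\le\bar d\le8K\ell\}$. Let $\cU=\{3\ell/4\le\bar d\le3K\ell/2\}$. Choose a smooth nondecreasing function $\vartheta$ with $\vartheta'\le1$ and $|\vartheta''|\le C\ell^{-2}$, which is the identity on $[\ell^2/8,2K^2\ell^2]$ and is constant on each of $(-\infty,\ell^2/16]$ and $[4K^2\ell^2,\infty)$.

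\begin{lemma}\label{l:F}
Let $\eta>0$. If $\sigma$ is small, then $J$ is large, and then $i$ is large, there is a smooth function $F$ on $M$ such that, with respect to $h$,
\begin{itemize}
\item[(b1)] $|F-\vartheta(\bar d^{\,2}/2)|\le C\ell$ and $|\nabla^kF|\le C_k\ell$ on $M$, for $k\ge1$;
\item[(b2)] $\ell^2|\Rm_h|+|\nabla^2F-h|\le\eta$ on $\cU$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Psi$ for quantities which tend to $0$ as $J\to\infty$ with $\ell$ fixed, $i$ being large in terms of $J$. With respect to $\bar g$, the function $f=\lambda^{-2}f_m$ satisfies
\[
|\nabla f|\le C\ell,\qquad |f-\bar d^{\,2}/2|\le\Psi,\qquad \fint_{B}|\nabla^2f-\bar g|^2\le\Psi
\]
on $\{\bar d\le8K\ell\}$, where $B$ is any unit ball in this set. Put $F_0=\vartheta(f)$, extended by a constant to $M$. Its gradient is supported in $\{\ell/4\le\bar d\le3K\ell\}$. Apply Proposition \ref{p:smooth}(4) to $\hat g$ and $F_0$, with $L=C\ell$. This gives $F$ and (b1).

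On every unit $\hat g$-ball, the averages of $|\Rm_{\hat g}|^{n/2}$ and $|\nabla^2F_0-\hat g|^2$ are at most $C$. If the center of the ball is within $\hat g$-distance $\ell/5$ of $\cU$, then $F_0=f$ and $\hat g=\bar g$ on the ball. In that case both averages are at most $\Psi$, by \eqref{e:neckenergy} and the estimate above. Hence on $\cU$,
\[
(|\Rm_{\hat g}|^{n/2})^*+(|\nabla^2F_0-\hat g|^2)^*\le\Psi+Ce^{-\ell/5}.
\]
Now (b2) follows from Proposition \ref{p:smooth}(1) and (4), by taking first $\ell$ and then $J$ large.
\end{proof}

For $t\in[\ell,K\ell]$ put $W_t=\{F\le t^2/2\}$. We call $W=W_{K\ell}$ the body region, and put $N=\partial W$. By (b1),
\begin{align}\label{e:sandwich}
\{\bar d\le t-C\}\subset W_t\subset\{\bar d\le t+C\}.
\end{align}

\begin{proposition}\label{p:neck}
For suitable $K(n)$ and $\eta(n)$, and with $\sigma,J,i$ chosen as above, the following holds.
\begin{itemize}
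\item[(1)] $|\nabla F|_h\ge C^{-1}\ell$ on $\{0.9\ell\le\bar d\le1.1K\ell\}$. The set $W$ is a connected smooth compact domain, and $W\setminus{\rm int}\,W_\ell$ is diffeomorphic to $N\times[0,1]$.
\item[(2)] The metric induced by $h$ on $N$ has positive curvature operator.
\item[(3)] $N$ is connected, and $\pi_1(N)\to\pi_1(W)$ is surjective.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $0.9\ell\le\bar d(y)\le1.1K\ell$. Let $y'$ be the point at $\bar g$-distance $c\ell$ from $y$ on a minimal $\bar g$-geodesic from $y$ to $p$. By Proposition \ref{p:smooth}(3) we can choose $c=c(n)\in(0,1/100)$ so that $d_h(y,y')\le\ell/100$. By the same estimate, a minimal $h$-geodesic from $y$ to $y'$ stays in $\cU$. So $F$ is convex along it, by (b2). Using (b1) we get, for large $\ell$,
\[
|\nabla F|(y)\,d_h(y,y')\ge F(y)-F(y')\ge0.8\,c\ell^2-C\ell\ge c\ell^2/2 .
\]
This proves the gradient bound, and the gradient flow gives the product structure. By \eqref{e:sandwich}, a component of $W$ not containing $p$ would lie in $\{|\bar d-K\ell|\le C\}$. It would contain a local minimum of $F$, which is impossible.

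(2) The second fundamental form of $N$ is the restriction of $\nabla^2F/|\nabla F|$. By (b1) and (b2) its eigenvalues are at least $(C\ell)^{-1}$. By the Gauss equation, the curvature operator of $N$ is at least $(C\ell)^{-2}-C\eta\ell^{-2}$. This is positive for small $\eta$.

(3) Here we use the metric $\bar g$, whose Ricci curvature on $W$ is almost nonnegative. The constants $c_n,C_n$ below do not depend on $K$. Put $R=K\ell/100\ge10\ell$. Let $E$ be a component of the collar $W\setminus{\rm int}\,W_\ell$, and choose $y\in E$ with $\bar d(y)=R$.

Suppose that (3) fails. We claim that there are a connected Riemannian covering $\tilde W\to W$, a lift $E_0$ of $E$ which projects isometrically onto $E$, a lift $p_0$ of $p$, and points
\[
y_0\in E_0,\quad y_1\notin E_0\qquad\text{with}\qquad \bar d(y_k)=R,\quad {\rm dist}(p_0,y_k)\le R+3\ell\quad(k=0,1).
\]
Here $\bar d$ is pulled back from $W$.

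If $N$ is disconnected, take $\tilde W=W$, $y_0=y$, and $y_1$ in another component of the collar. If $N$ is connected, take the covering associated with the image of $\pi_1(E)$, which is a proper subgroup of $\pi_1(W)$. Then $E$ has an isometric lift $E_0$. Let $\gamma$ be a minimal geodesic from $p$ to $y$, let $y_0\in E_0$ lie over $y$, and let $p_0$ be the initial point of the lift of $\gamma$ ending at $y_0$. Since $W$ deformation retracts onto $W_\ell\subset\{\bar d\le\ell+C\}$, the group $\pi_1(W,p)$ is generated by loops of length at most $3\ell$. So $p$ has a lift $p_1\ne p_0$ within distance $3\ell$ of $p_0$. Let $y_1$ be the endpoint of the lift of $\gamma$ starting at $p_1$. It lies over $y$ and differs from $y_0$, so $y_1\notin E_0$. This proves the claim.

Define $u=\min\{1,(\bar d/\ell-2)_+\}$ on $E_0$, and $u=0$ elsewhere on $\tilde W$. It vanishes near the inner boundary of $E_0$, so it is Lipschitz. By \eqref{e:sandwich} the balls $B_{R/2}(y_k)$ lie over the collar. Hence $u=1$ on $B_{R/2}(y_0)$ and $u=0$ on $B_{R/2}(y_1)$. By volume comparison, each of these balls fills a definite fraction of $B_{2R}(p_0)$. The closure of $B_{20R}(p_0)$ is compact and does not meet $\partial\tilde W$. So \eqref{e:Poin} and \eqref{e:pinch} give
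\[
c_n\le R^2\fint_{B_{4R}(p_0)}|\nabla u|^2\le\frac{R^2}{\ell^2}\,\frac{\Vol(B_{3\ell}(p))}{\Vol(B_{4R}(p))}\le C_nK^{2-n}.
\]
Since $n\ge3$, this is impossible when $K=K(n)$ is large.
\end{proof}

\subsection{Noncollapsing of Body Region}\label{ss:body}

We now show that a region with the topology found above cannot collapse with bounded curvature and diameter.

\begin{proposition}\label{p:body}
For $n\ge3$ and $b>0$ there is $\rv(n,b)>0$ with the following property. Let $(W^n,h)$ be compact and connected, with $|K_h|\le b$, $\diam(W)\le b$, and an isometric product collar $N\times[0,2]$ along its nonempty boundary $N$. Suppose that $N$ is connected and admits a metric with positive curvature operator, and that $\pi_1(N)\to\pi_1(W)$ is surjective. Then $\Vol(W)\ge\rv(n,b)$.
\end{proposition}

\begin{proof}
Let $Z$ be the double of $W$. By van Kampen's theorem $\pi_1(N)\to\pi_1(Z)$ is surjective, and by Myers' theorem $\pi_1(N)$ is finite. So the universal cover $\tilde Z$ is compact, and the preimage $\tilde N$ of $N$ is connected. It is orientable, being two sided in $\tilde Z$. It admits a metric with positive curvature operator, so it is a real homology sphere by Meyer's theorem \cite{Me}.

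Let $\eta>0$ be small, and suppose that $\Vol(W)$ is so small that Theorem \ref{t:CFG} applies to $Z$. Let $G$ be the torus of Remark \ref{r:torus}.

We first move $\tilde N$ to an invariant hypersurface. Choose a smooth function $\tau$ on $Z$ which is the collar coordinate on $N\times[-1,1]$, satisfies $|\tau|\ge1$ elsewhere, and has $|\nabla\tau|+|\nabla^2\tau|\le C(n)$. Such bounds then also hold for the invariant metric $h'$. Lift $\tau$ to $\tilde Z$. For $\gamma\in G$, the function $\tau\circ\gamma-\tau$ is at most $C\eta$ in absolute value, because orbits have small projections. Its Hessian is at most $C$, because $\gamma$ is an isometry. By Taylor's formula along geodesics, its gradient is at most $C\sqrt\eta$. So the average $\bar\tau$ of $\tau$ over $G$ is $C^1$-close to $\tau$. For small $\eta$, the set $\Omega=\{\bar\tau\ge0\}$ is therefore a smooth compact invariant domain, and $\Sigma=\partial\Omega$ is a graph over $\tilde N$.

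The action has finitely many isotropy algebras, and all of them are proper. Choose a circle in $G$ whose generator lies in none of them. Its Killing field $X$ vanishes nowhere and is tangent to $\Sigma$. If $n$ is odd, this contradicts $\chi(\Sigma)=2$.

Let $n=2k$, and let $\beta=|X|^{-2}h'(X,\cdot)$. This form is invariant and $\beta(X)=1$, so $\iota_Xd\beta=0$. Hence the top degree form $(d\beta)^k$ vanishes. By Stokes' theorem,
\begin{align}\label{e:Stokes}
\int_\Sigma\beta\wedge(d\beta)^{k-1}=\int_\Omega(d\beta)^k=0 .
\end{align}
On the other hand, the locally free circle action on $\Sigma$ has a Gysin sequence
\[
\cdots\to H^{q}(\Sigma)\xrightarrow{\ \iota_X\ }H_B^{q-1}\xrightarrow{\ \wedge e\ }H_B^{q+1}\to H^{q+1}(\Sigma)\to\cdots,
\]
where $H_B^*$ is the cohomology of the basic forms and $e=[d\beta]$. Since $H^q(\Sigma)=0$ for $q=1,3,\dots,2k-3$, we find successively that $e,e^2,\dots,e^{k-1}$ are nonzero. The map $\iota_X$ sends $[\beta\wedge(d\beta)^{k-1}]\in H^{2k-1}(\Sigma)$ to $e^{k-1}$, so this class is nonzero. As $\Sigma$ is connected and oriented, this contradicts \eqref{e:Stokes}.
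\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nobubble}]
Fix $\sigma$ and $J$ so that Proposition \ref{p:neck} holds for all large $i$. Write $C'$ for constants independent of $i$.

On $\{d\le 2^m\}\supset W$ we have $2^{j_0}\le\rho\le2^{J+1}$. By (a2) and volume comparison, each unit $\hat g$-ball centered in $W$ has volume between $V_i/C'$ and $C'V_i$, and $C'$ such balls cover $W$. By Proposition \ref{p:smooth}(2),
\begin{align}\label{e:volW}
\Vol_h(W)\le C'V_i,\qquad \Vol_h(B^h_1(x))\ge V_i/C'\quad\text{for }x\in W .
\end{align}

The flow of $-\nabla F/|\nabla F|^2$ identifies a collar of $N$ in $W$ with $N\times[0,3]$. On this collar, the vector field and $\Rm_h$ are bounded independently of $i$, together with their covariant derivatives of each order. So there $h$ is uniformly equivalent to the product metric $h|_N+d\tau^2$, and bounded in $C^2$ with respect to it. Using a fixed cutoff in $\tau$, change $h$ in the collar so that it equals the product metric on $N\times[0,2]$.

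The new metric on $W$ has curvature bounded by $C'$ and volume at most $C'V_i$. By following the same flow, every point of $W$ can be joined to $W_\ell$ by a path of length at most $C'$. Unit $h$-balls centered in $W_\ell$ lie in the unchanged part of $W$. So \eqref{e:volW} and a packing argument bound the intrinsic diameter of $W$ by $C'$.

Propositions \ref{p:neck} and \ref{p:body} now give a positive lower bound for $V_i$. This contradicts $V_i\to0$.
\end{proof}

\subsection{Proving Theorem \ref{t:nobubble}}\label{ss:proof}

We may assume $\epsilon\le\epsilon_0(n)$. If the theorem fails, there are balls $B_2(o_i)$ satisfying its curvature hypotheses, with $V_i:=\Vol(B_2(o_i))\to0$, and there are $x_i\in B_1(o_i)$ and $r_i\to0$ with $\cE_{r_i}(x_i)>\epsilon$. Volume comparison along a chain of balls gives
\begin{align}\label{e:relvol}
\Vol(B_r(x))\ge c(n)V_i\,r^n\qquad\text{for }x\in B_{3/2}(o_i),\ r\le1/4 .
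\end{align}

For $x\in B_{3/2}(o_i)$ define the energy scale
\[
\varrho(x)=\sup\{r\le1/4:\ \cE_{r'}(x)\le\epsilon\text{ for all }r'\le r\}.
\]
For each $i$ it has a positive infimum, and $\varrho(x_i)\le r_i$. Start at $x=x_i$. Whenever some point $x'$ has $d(x,x')<r_i^{-1/2}\varrho(x)$ and $\varrho(x')<\varrho(x)/2$, move to $x'$. The total distance traveled is at most $2r_i^{1/2}$, so for large $i$ the process stays in $B_{5/4}(o_i)$, and it stops. We reach a point $p_i$ such that $\varrho_i:=\varrho(p_i)\le r_i$, and $\varrho\ge\varrho_i/2$ on the ball of radius $r_i^{-1/2}\varrho_i$ about $p_i$. By continuity, $\cE_{\varrho_i}(p_i)=\epsilon$.

Only the geometry of $B_{3/2}(o_i)$ matters from now on. Take a smooth compact domain between $B_{7/4}(o_i)$ and $B_2(o_i)$, make the metric a product near its boundary, and double it. In this way we may assume that the manifolds are closed.

Multiply distances by $2/\varrho_i$ and put $R_i=2r_i^{-1/2}$. Then (a1) holds for large $i$. The energy is scale invariant and at most $\Lambda V_i$, which gives (a3). The lower bound in (a2) is \eqref{e:relvol}. Finally $\cE_2(p_i)=\epsilon$ in the new scale, so
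\[
\Vol(B_2(p_i))=\frac{2^n}{\epsilon}\int_{B_2(p_i)}|\Rm|^{n/2}\le\frac{2^n\Lambda}{\epsilon}V_i ,
\]
which gives the upper bound in (a2). This contradicts Proposition \ref{p:nobubble}. \qed

\begin{proof}[Proof of Corollary \ref{c:Einstein}]
An Einstein metric satisfies $\Delta|\Rm|\ge-c(n)|\Rm|^2$. By \eqref{e:Sob} and Moser iteration, $\cE_r(x)\le\epsilon(n)$ implies $|\Rm|(x)\le C(n)r^{-2}$ for $x\in B_1(p)$ and $r\le1/10$; see \cite{An92} and \cite[Section 1]{CT}. Now apply Theorem \ref{t:nobubble}.
\end{proof}

\section{Finite diffeomorphism without lower volume bound}

\subsection{Proving Theorem \ref{t:flow}}

Let $(M,g)\in\cM(n,D,\Lambda)$. By volume comparison, $\fint_{B_2(p)}|\Rm|^{n/2}\le C(n,D)\Lambda$ for all $p$. Let $\epsilon=\epsilon(n,\alpha)$ be small. If $\Vol(M)\le\rv_0$, Theorem \ref{t:nobubble} gives $\cE_r\le\epsilon$ on $M$ for all $r\le r_0$, where we may assume $r_0\le1$. Rescale so that $r_0=1$. The diameter is then at most $D'=D'(n,D,\Lambda,\alpha)$.

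For each $t\in(0,1]$ the metric $t^{-1}g$ is $S(n)$-regular, by \eqref{e:BG} and \eqref{e:Sob}, and Proposition \ref{p:smooth} applies to it. So the flow from $g$ exists on $[0,1]$. For small $\epsilon$ it satisfies $|\Rm|\le\alpha/t$ and $|\Ric|\le\alpha/(2t)$. Moreover, with $C_1=C_1(n)\ge1$,
\[
d_g-C_1\sqrt t\le d_{g(t)}\le C_1(d_g+\sqrt t),\qquad t^{\alpha/2}d_{g(t)}\le d_{g(1)}\le t^{-\alpha/2}d_{g(t)} .
\]
Given $x\ne y$, put $r=d_g(x,y)\le D'$ and $t=\min\{1,(r/2C_1)^2\}$. Then $r/2\le d_{g(t)}(x,y)\le2C_1r$, and $t$ is comparable to $r^2$. The bi-H\"older estimate follows.

Since the diameter is at most $D'$, a bounded number of unit balls cover $M$, and each has volume comparable to $\Vol(M)$. So the volume estimate follows from Proposition \ref{p:smooth}(2). Scaling back, we take $T=r_0^2$. \qed

\subsection{Proving Theorems \ref{t:main} and \ref{t:finite}}

Let $\rv_0$ and $T$ be given by Theorem \ref{t:flow} with $\alpha=1/2$. If $\Vol(M)\le\rv_0$, then $h=T^{-1}g(T)$ has the properties required in Theorem \ref{t:main}.

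If $\Vol(M)>\rv_0$, note that $\Vol(M)\le C(n,D)$, so that $\int_M|\Rm|^{n/2}\le C(n,D)\Lambda$. By \cite[Theorem 1.1]{JW}, these manifolds have finitely many diffeomorphism types. Fix a metric with $|K|\le1$ on each type. The diameters and volumes of these finitely many metrics satisfy the required bounds. This proves Theorem \ref{t:main}.

For closed manifolds with $|K|\le1$ and bounded diameter, statements (1) and (2) of Theorem \ref{t:finite} are theorems of Petrunin--Tuschmann \cite{PT}; see also \cite{FR} for (1). Statement (3) is Gromov's theorem \cite{Gr}. By Theorem \ref{t:main} they hold for $\cM(n,D,\Lambda)$. \qed

\end{document}
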